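\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\F}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\PG}{PG}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\AGL}{AGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PGaL}{P\Gamma L}

\begin{document}

\title{On the Isomorphism of Cyclic Difference Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
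\noindent
Equivalent difference sets have isomorphic designs, but the converse fails
in abelian groups. For cyclic groups the converse has been known for special
group orders, for projective planes and for particular families. In this
paper we prove it for all parameters: two cyclic difference sets have
isomorphic designs if and only if they are equivalent. We then describe the
full automorphism group of an arbitrary non-trivial cyclic symmetric design.
It is generated by translations, multipliers and commuting quasisimple normal
subgroups of projective linear type, each of which forces a decomposition of
the difference set. As an application, we show that an abelian difference set
whose design is isomorphic to that of a non-trivial cyclic difference set is
itself cyclic, and is equivalent to it. The proofs show that the regular
abelian subgroups of the automorphism group form a single conjugacy class.
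\end{abstract}

\section{Introduction}

Let $A$ be a group of order $v$. A $k$-subset $D$ of $A$ is called a
$(v,k,\lambda)$ \emph{difference set} if the equation
\[
xy^{-1}=a
\]
has exactly $\lambda$ solutions $(x,y)\in D\times D$ for every $a\neq 1$ in
$A$. The number $n:=k-\lambda$ is the \emph{order} of $D$. We call $D$
\emph{non-trivial} if $n\geq 2$, which excludes only $k=0,1,v-1,v$, and we
call it abelian or cyclic if $A$ is so. The translates $aD$ are the blocks of
a symmetric design $\dev D$ with point set $A$.

The classical cyclic examples are the Singer difference sets, whose designs
consist of the points and hyperplanes of a finite projective space. Many
further families are known, among them those of Gordon, Mills and Welch
(GMW) \cite{GMW} and of Dillon and Dobbertin \cite{DD}; see
\cite{Baumert} and \cite[Ch.~VI]{BJL} for the general theory. Different
families often share their parameters, so one has to decide when two
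difference sets are the same.

There are two natural ways to do this. Difference sets $D\subseteq A$ and
$D'\subseteq A'$ are \emph{equivalent} if some group isomorphism $A'\to A$
maps $D'$ onto a translate of $D$. For subsets of $\ZZ_v$ this says that
$D=tD'+b$ with $\gcd(t,v)=1$, which is easy to test. They are
\emph{isomorphic} if $\dev D$ and $\dev D'$ are isomorphic designs, and here
all $v!$ bijections are allowed. Equivalent difference sets are isomorphic.
The converse is false even within a fixed elementary abelian $2$-group
\cite{PP}. The isomorphism problem for cyclic difference sets asks whether
the converse holds in cyclic groups. The analogous statement for circulant
graphs, \'Ad\'am's conjecture, is false \cite{ET}.

To our knowledge, this problem has been solved only in special cases. For
prime $v$ the answer is positive by the Bays--Lambossy theorem from the early
1930s, which P\'alfy \cite{Palfy} extended to all $v$ with
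$\gcd(v,\varphi(v))=1$. Kantor \cite{Kantor} solved the problem within the
family of GMW difference sets by determining their automorphism groups.
Jungnickel \cite{Jungnickel} solved it for $\lambda=1$. His theorem was
extended to all cyclic balanced configurations by Koike, Kov\'acs,
Maru\v{s}i\v{c} and Muzychuk \cite{KKMM}; there, too, two points lie on at
most one block. In other cases non-isomorphism has been proved family by
family, by computing $p$-ranks or Smith normal forms as in \cite{CX}.

The main result of this paper is a complete answer: \emph{isomorphic cyclic
difference sets are equivalent}. We prove moreover that, for non-trivial
difference sets, it is enough that one of the two groups is cyclic and the
other abelian. On the way we obtain a description of the automorphism group
of every non-trivial cyclic symmetric design. Earlier results of this kind
are those of Ott \cite{Ott} for planes and of Kantor \cite{Kantor} for GMW
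designs.

Our starting point is the method by which Bracken, Byrne, McGuire and Nebe
\cite{BBMN} showed that a quadratic APN function that is CCZ-equivalent to a
Gold function is EA-equivalent to it. If the relevant regular subgroups of an
automorphism group are all conjugate, then any isomorphism can be corrected
to one that normalizes the translations, and such a map is affine. In the
theory of Cayley objects this principle is due to Babai \cite{Babai}. In
\cite{BBMN} conjugacy is read off from an automorphism group that is already
known. Here the group is unknown, and we use instead a bound of Feit
\cite{Feit} on the number of fixed points of an automorphism. It allows us to
enlarge the intersection of two regular cyclic subgroups step by step until
they coincide.

We also borrow two techniques from the literature on Cayley objects. Passing
through the primitive sections of a group with a regular cyclic subgroup is
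the approach of Muzychuk \cite{Muzychuk} and of Muzychuk and Ponomarenko
\cite{MP}. Restricting an automorphism to a class of points with a common
stabilizer is a standard device for circulant graphs and configurations; see
\cite{KKMM} and Dobson and Morris \cite{DM}. Our proofs depend on the
classification of finite simple groups, through Theorem~\ref{jones} and the
list of $2$-transitive groups.

Section~\ref{prelim} contains the reduction to conjugacy and the facts on
primitive groups that we quote. In Section~\ref{cyclic} we establish the
property of cyclic symmetric designs on which everything else rests. The main
result is proved in Section~\ref{mainsec}. Section~\ref{autos} describes the
automorphism group, and Section~\ref{noniso} applies this description to
abelian difference sets and gives a consequence for Hadamard matrices.

\section{Equivalence of difference sets and designs}\label{prelim}

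From now on $C$ is a cyclic group of order $v$ and $D\subseteq C$ is a
non-trivial $(v,k,\lambda)$ difference set of order $n$. We write $\cP$ and
$\cB$ for the sets of points and blocks of $\dev D$, and
\[
G:=\Aut(\dev D).
\]
We identify $C$ with the group of translations, so that $C\leq G$ acts
regularly on $\cP$ and on $\cB$. The word \emph{block} always means a block of
a design, and orbits are orbits on points unless we say otherwise. Groups act
on the left, and $V_x$ is the stabilizer of $x$ in a group $V$.

The first statement is the principle of \cite{Babai,BBMN} in our setting.

\begin{proposition}\label{babai}
Let $D'$ be a difference set in a group $A$, and let
$\pi:\dev D'\to\dev D$ be an isomorphism. If the regular subgroup
$\pi A\pi^{-1}$ of $G$ is conjugate to $C$ in $G$, then $D'$ is equivalent to
$D$.
\end{proposition}

\begin{proof}
After composing $\pi$ with an element of $G$ we have $\pi A\pi^{-1}=C$. After
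composing with a translation we also have $\pi(1)=1$. Then
$\pi(a)=(\pi a\pi^{-1})(1)$ for $a\in A$, so $\pi$ is a group isomorphism. It
maps $D'$ to a block, that is, to a translate of $D$.
\end{proof}

Give $\RR^{\cP}$ and $\RR^{\cB}$ their standard bases and inner products. The
incidence map
\[
\iota:\RR^{\cP}\to\RR^{\cB},\qquad e_x\mapsto\sum_{B\ni x}e_B,
\]
commutes with $G$. Every point lies on $k$ blocks and any two points lie on
$\lambda$ blocks, so
\begin{equation}\label{gram}
\langle\iota f,\iota f'\rangle
=n\langle f,f'\rangle+\lambda\langle f,\mathbf 1\rangle\langle f',\mathbf 1\rangle .
\end{equation}
In particular $\iota$ is bijective. This has the following well-known
consequence.

\begin{lemma}\label{orbits}
Let $U\leq G$ and $g\in G$. Then $U$ has equally many orbits on $\cP$ and on
$\cB$. If $g$ permutes the $U$-orbits on $\cP$, then it permutes the
$U$-orbits on $\cB$, and it fixes equally many orbits of each kind.
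\end{lemma}

\begin{proof}
The map $\iota$ restricts to an isomorphism between the two spaces of
$U$-fixed vectors. Each of these has the characteristic vectors of the orbits
as a basis. It is $g$-invariant exactly when $g$ permutes the orbits, and then
the trace of $g$ on it is the number of fixed orbits.
\end{proof}

We need the following results of Jones \cite{Jones} and Li \cite{Li}.

\begin{theorem}\label{jones}
Let $X$ be a primitive permutation group of degree $m\geq2$ with a regular
cyclic subgroup. Then one of the following holds.
\begin{enumerate}
\item[(1)] $m=p$ is prime and $X\leq\AGL_1(p)$.
\item[(2)] $m=4$ and $X=S_4$, or $m\geq 6$ and $A_m\leq X\leq S_m$.
\item[(3)] $\PGL_d(q)\leq X\leq\PGaL_d(q)$, acting on the $m=(q^d-1)/(q-1)$
points of $\PG(d-1,q)$, where $d\geq2$ and $(d,q)\neq(2,2),(2,3)$.
\item[(4)] $(X,m)$ is $(\PSL_2(11),11)$, $(M_{11},11)$ or $(M_{23},23)$.
\end{enumerate}
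In case (3), every regular abelian subgroup of $\PGaL_d(q)$ is cyclic, and
unless $(d,q)=(2,8)$ it is a Singer subgroup of $\PGL_d(q)$.
\end{theorem}

Here $A_5$ and $S_5$ on five points are counted under (3), with
$(d,q)=(2,4)$. Apart from $S_4$, the groups in (2)--(4) are almost simple and
have $2$-transitive socle. The Singer subgroups are conjugate in $\PGL_d(q)$.
They are even conjugate under $\PSL_d(q)$, since each of them maps onto
$\PGL_d(q)/\PSL_d(q)$.

\begin{lemma}\label{prim}
Let $X$ be as in (2), (3) or (4), and let $A$ and $A'$ be regular cyclic
subgroups of $X$.
\begin{enumerate}
\item[(a)] Some $X$-conjugate of $A'$ meets $A$ non-trivially.
\item[(b)] Every automorphism of $X$ that centralizes $A$ is conjugation by
an element of $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $m$ is prime, then $A$ and $A'$ are Sylow subgroups. Let $m$ be
composite. In case (2), take elements of $A$ and $A'$ of the same prime order
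$p$. Both consist of $m/p\geq2$ cycles of length $p$. Such a permutation
commutes with an odd permutation, so the two are conjugate under $A_m$. In
case (3), the groups $A$ and $A'$ are conjugate unless $(d,q)=(2,8)$. In that
case their subgroups of order $3$ lie in $\PSL_2(8)$, which has index $3$ in
$\PGaL_2(8)$. They are conjugate there because $\PSL_2(8)$ has cyclic Sylow
$3$-subgroups.

(b) By \cite[Sec.~2]{MP}, an automorphism of a primitive group that
centralizes a regular cyclic subgroup is inner. A regular abelian group is its
own centralizer in the symmetric group, and (b) follows.
\end{proof}

\section{Cyclic symmetric designs}\label{cyclic}

Feit \cite{Feit} showed that a non-identity automorphism of a non-trivial
symmetric design fixes at most half of the points. We need to know that
equality is impossible in the cyclic case, so we include a proof that covers
the extremal case. It uses a theorem of Turyn \cite{Turyn}: \emph{if a cyclic
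difference set has $v=4n$, then $n$ is odd}.

\begin{lemma}\label{half}
An element $g\neq1$ of $G$ fixes fewer than $v/2$ points.
\end{lemma}

\begin{proof}
Replacing $D$ by its complement and $g$ by a power, we may assume that
$k\leq v/2$ and that $g$ has prime order. Let $S$ and $S'$ be the sets of
points and blocks moved by $g$. They have the same size $s$ by
Lemma~\ref{orbits}. Suppose that $s\leq v/2$.

For $x\in S$, there are $n$ blocks that contain $x$ but not $gx$, and $n$ that
contain $gx$ but not $x$. All of them lie in $S'$. Hence $s\geq2n$, and there
are at least $ns$ incident pairs in $S\times S'$. Write the characteristic
vectors of $S$ and $S'$ as $(s/v)\mathbf 1$ plus a vector orthogonal to
$\mathbf 1$. Then (\ref{gram}) and the Cauchy--Schwarz inequality give
\[
ns\leq\langle\iota\mathbf 1_S,\mathbf 1_{S'}\rangle
\leq \frac{ks^2}{v}+\sqrt n\,s\Bigl(1-\frac sv\Bigr).
\]
As $s/v\leq1/2$, this yields $2n\leq k+\sqrt n$, that is,
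$\lambda\geq n-\sqrt n$. Put $\mu:=v-2k+\lambda\geq\lambda$. The identity
$k(k-1)=\lambda(v-1)$ can be written as
$\lambda\mu=(n-\sqrt n)(n+\sqrt n)$. Therefore
$v-2n=\lambda+\mu\leq 2n$. Together with $2n\leq s\leq v/2$ this shows that
$v=4n$ and $s=2n$.

So for each $x\in S$, every block in $S'$ contains exactly one of $x$ and
$gx$. If $g$ had odd order, the same would hold for $g^2$. A block in $S'$
would then contain exactly one of any two of the points $x,gx,g^2x$, which is
impossible. Thus $g$ is an involution, with $n$ orbits on $S$ and $n$ orbits
on $S'$. Choose one point $x$ from each orbit on $S$. The $n$ vectors
$\iota(e_x-e_{gx})$ are pairwise orthogonal by (\ref{gram}). They vanish
outside $S'$ and take opposite values $\pm1$ at $B$ and $gB$ for $B\in S'$.
Keeping one coordinate from each orbit on $S'$, we obtain a Hadamard matrix of
order $n\geq2$. So $n$ is even, contrary to Turyn's theorem.
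\end{proof}

The next proposition is the key property of cyclic symmetric designs.

\begin{proposition}\label{kernel}
Let $Z\leq C$. If $g\in G$ centralizes $Z$ and fixes every $Z$-orbit, then
$g\in Z$.
\end{proposition}

\begin{proof}
Let $V$ be the group of all such $g$. It is normalized by $C$, and by
Lemma~\ref{orbits} it also fixes every $Z$-orbit on blocks. On each $Z$-orbit
of points or blocks, an element of $V$ commutes with the regular abelian group
$Z$, and so acts as an element of $Z$. Hence $V$ is abelian and
$V=Z\times V_a$ for each point or block $a$. Fix a point $x$. We must show
that $V_x=1$.

Suppose first that $Z=\langle z\rangle$ has prime order $p$, and that
$V_x\neq1$. Let $\Omega$ be the set of all points and blocks $a$ with
$V_a=V_x$. It is a union of $Z$-orbits. The classes of points with a common
stabilizer in $V$ are permuted transitively by $C$, and there are at least two
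of them because $V$ is faithful on $\cP$. So $\Omega$ contains at most $v/2$
points.

Let $h$ act as $z$ on $\Omega$ and as the identity on all other points and
blocks. We claim that $h\in G$. Consider a point $y$ and a block $B$. If both
or neither lie in $\Omega$, then $h$ clearly preserves their incidence or
non-incidence. If exactly one does, then $V_y$ and $V_B$ are different
subgroups of index $p$. So $V$ is transitive on $Zy\times ZB$, and incidence
is constant on this set, which contains $(hy,hB)$. This proves the claim. But
$h\neq1$ fixes at least $v/2$ points, contrary to Lemma~\ref{half}.

Now let $Z$ be arbitrary, and suppose that $g\in V_x$ has prime order $p$. On
each $Z$-orbit, $g$ acts as an element of $Z$ of order dividing $p$. Since $Z$
is cyclic, all these elements lie in one subgroup $P$ of order $p$. By the
first case $g\in P$, which is impossible since $g$ fixes $x$.
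\end{proof}

\begin{example}\label{grid}
Take as points the cells of a $4\times4$ array, and for each cell take as a
block the six other cells in its row and column. This is a symmetric
$(16,6,2)$ design on which $S_4\times S_4$ acts. An interchange of two rows
fixes exactly half of the points. The design admits both $\ZZ_4^2$ and
$\ZZ_2^4$ as regular groups, and so it arises from inequivalent abelian
difference sets. Thus Lemma~\ref{half} and our main result both fail if
``cyclic'' is replaced by ``abelian''.
\end{example}

\section{Cyclic difference sets with isomorphic designs}\label{mainsec}

\begin{definition}
Let $C\leq H\leq G$. A subgroup $U\leq C$ is \emph{$H$-admissible} if $H$
permutes the $U$-orbits.
\end{definition}

Since $C$ is regular and abelian, every $H$-invariant partition of $\cP$
consists of the orbits of an $H$-admissible subgroup. The group $C$ is
admissible, and so is every subgroup of $C$ that is normal in $H$.
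Intersections of admissible subgroups are admissible.

We fix the following notation. Let $C\leq H\leq G$, let $Z$ be a proper
subgroup of $C$ that is normal in $H$, and let $Y$ be minimal among the
$H$-admissible subgroups that properly contain $Z$. Put $m:=|Y:Z|$ and
\begin{equation}\label{defK}
K:=\{g\in H\mid g\text{ centralizes $Z$ and fixes every $Y$-orbit}\}.
\end{equation}
Then $Y\leq K\trianglelefteq H$. For $1\leq i\leq t:=|C:Y|$, let $\Sigma_i$ be
the set of the $m$ orbits of $Z$ inside the $i$th orbit of $Y$. Let $H_i$ be
the group induced on $\Sigma_i$ by its stabilizer in $H$, and let
$K_i\trianglelefteq H_i$ be the group induced by $K$. The group $C$ permutes
the $\Sigma_i$ transitively, so the pairs $(H_i,K_i)$ are all permutation
isomorphic. By the minimality of $Y$, the group $H_i$ is primitive. It
contains the regular cyclic group $Y/Z$, so it occurs in
Theorem~\ref{jones}. Finally, Proposition~\ref{kernel} gives an embedding
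\begin{equation}\label{embed}
K/Z\leq K_1\times\dots\times K_t .
\end{equation}

\begin{lemma}\label{affine}
Suppose that $H_1$ is as in case (1) of Theorem~\ref{jones}, as it must be if
$m=2$. Then $Y$ is the only cyclic subgroup of $K$ that contains $Z$ with
index $m$. In particular, $Y$ is normal in $H$.
\end{lemma}

\begin{proof}
Here $m=p$ is prime. By (\ref{embed}), the group $K/Z$ has a normal elementary
abelian Sylow $p$-subgroup $V/Z$. As $Z$ is central in $V$, the group $V$ is
nilpotent of class at most $2$. Let $Q$ and $R$ be the Sylow $p$-subgroups of
$V$ and $Y$. It suffices to show that $R$ is the only cyclic subgroup of its
order in $Q$.

Let $P$ be the subgroup of order $p$ in $R$. For $a,b\in Q$ we have
$[a,b]\in Z$ and $[a,b]^p=[a^p,b]=1$. So $[Q,Q]\leq P\cap Z$. It follows that
$P$ is central in $Q$, since either $P\leq Z$ or $Q$ is abelian. Fix a point
$x$. We have $V=YV_x$, and $V_x$ embeds in $V/Z$. Hence $V_x$ is an elementary
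abelian $p$-group and $Q=RV_x$.

If $|R|=4$, let $Q_0$ be the centralizer of $R$ in $Q$. Otherwise let
$Q_0:=Q$. In both cases $Q_0$ contains $R$ and is normalized by $C$. Let
$g\in Q_0$ satisfy $g^p=1$, and write $g=yh$ with $y\in R$ and
$h\in Q_0\cap V_x$. Then
\[
1=g^p=y^p\,[h,y]^{p(p-1)/2}.
\]
If $p$ is odd, this gives $y^p=1$. If $p=2$, it gives $y^4=1$, and we check
that $y$ commutes with $h$. For $|R|\geq8$ this holds because $y\in Z$, for
$|R|=4$ by the definition of $Q_0$, and for $|R|=2$ because $y\in P$. So again
$y^p=1$. Thus $y\in P$ and $gx\in Px$.

The same applies to all $C$-conjugates of $g$, so $g$ fixes every $P$-orbit.
By Proposition~\ref{kernel}, $g\in P$. Therefore $Q_0\cap V_x=1$ and $Q_0=R$.
If $Q\neq R$, then $R$ is a self-centralizing normal subgroup of order $4$ in
$Q$, with complement $V_x$. In this case $Q$ is dihedral of order $8$, and $R$
is its only cyclic subgroup of order $4$.
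\end{proof}

\begin{lemma}\label{faithful}
Suppose that $H_1$ is as in case (2), (3) or (4) of Theorem~\ref{jones}. Then
$K/Z$ acts faithfully on $\Sigma_1$, as one of the groups in (2), (3) or (4).
\end{lemma}

\begin{proof}
Let $J$ be the kernel of $K/Z$ on $\Sigma_1$.

Assume first that $H_1$ is almost simple. Then each $K_i$ contains the socle
of $H_i$, so it is one of the almost simple groups in (2)--(4). Suppose that
$J$ contains a minimal normal subgroup $M$ of $K/Z$. A minimal normal subgroup
of $K/Z$ maps to $K_i$ either trivially or isomorphically onto the socle. Call
the set of indices $i$ of the second kind its \emph{support}. By
(\ref{embed}) the support is not empty, so $M$ is non-abelian simple.
Different minimal normal subgroups commute, so their supports are disjoint.
The support of $M$ does not contain $1$, while that of some $C$-conjugate of
$M$ does. Hence the support of $M$ has at most $t/2$ elements.

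The derived group of the preimage of $M$ in $K$ is perfect and non-trivial.
For $i$ outside the support, it fixes each $Z$-orbit in $\Sigma_i$. It acts on
such an orbit as a subgroup of $Z$, and therefore trivially. So it fixes at
least $v/2$ points, contrary to Lemma~\ref{half}. Hence $J=1$.

Assume now that $H_1=S_4$. Each $K_i$ is a normal subgroup containing a
$4$-cycle, so $K_i=S_4$. Let $N_i$ be the normal four-group of $K_i$, and
define $V\trianglelefteq H$ by
$V/Z:=(K/Z)\cap(N_1\times\dots\times N_t)$. Then $Y_0:=V\cap Y$ has index $2$
in $Y$. The group $N_i$ preserves every partition of $\Sigma_i$ into two
pairs, so $Y_0$ is $VC$-admissible. We apply Lemma~\ref{affine} in the group
$VC$, first to $Z<Y_0$ and then to $Y_0<Y$. It shows that $Y$ is normal in
$VC$. Hence
\[
[V,Y]\leq V\cap Y=Y_0 .
\]
The $N_i$ are irreducible $\F_2K$-modules on which $Y$ acts non-trivially. The
submodule $V/Z$ of their direct sum is a direct sum of $s\geq1$ such modules,
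so $[V/Z,Y]$ has order at least $2^s$. As $|Y_0/Z|=2$, we get $s=1$. Thus
$V/Z$ maps isomorphically onto each $N_i$. It follows that $J$ meets $V/Z$
trivially, and so centralizes it. Each $N_i$ is its own centralizer in $K_i$,
whence $J\leq V/Z$ and $J=1$.
\end{proof}

\begin{theorem}\label{conj}
All regular cyclic subgroups of $G$ are conjugate.
\end{theorem}

\begin{proof}
Let $C'$ be a regular cyclic subgroup, chosen in its conjugacy class so that
$Z:=C\cap C'$ is as large as possible. Suppose that $Z\neq C$. The group
$H:=\langle C,C'\rangle$ centralizes $Z$, so we may choose $Y$ and $K$ as
above. The $Y$-orbits form a $C'$-invariant partition. They are therefore the
orbits of the subgroup $Y'\leq C'$ of order $|Y|$. We have $Z\leq Y'\leq K$.

If Lemma~\ref{affine} applies, then $Y=Y'\leq C\cap C'=Z$, which is false.
Otherwise Lemma~\ref{faithful} applies, and $Y/Z$ and $Y'/Z$ are regular
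cyclic subgroups of the primitive group $K/Z$. By Lemma~\ref{prim}(a) there is
$g\in K$ such that $Y\cap gY'g^{-1}$ properly contains $Z$. Then so does
$C\cap gC'g^{-1}$, contrary to the choice of $C'$.
\end{proof}

Two trivial difference sets of the same size in $\ZZ_v$ are translates of each
other. So Proposition~\ref{babai} and Theorem~\ref{conj} together give our
main result.

\begin{theorem}\label{main}
Let $D_1$ and $D_2$ be difference sets in $\ZZ_v$. Then $\dev D_1$ and
$\dev D_2$ are isomorphic if and only if $D_2=tD_1+b$ for some
$t\in\ZZ_v^*$ and $b\in\ZZ_v$.
\end{theorem}

\section{Automorphisms of cyclic symmetric designs}\label{autos}

The obvious automorphisms of $\dev D$ form the normalizer $N_G(C)$. In
additive notation they are the maps $x\mapsto tx+b$, where $t$ is a
\emph{multiplier}, that is, a unit such that $tD$ is a translate of $D$. We
now find out what else $G$ can contain.

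In this section $H=G$, and $Z$ is the largest subgroup of $C$ that is normal
in $G$. Suppose that $Z\neq C$, and take $Y$, $m$ and $K$ as in
Section~\ref{mainsec}. Since $Y$ is not normal in $G$, Lemmas~\ref{affine}
and~\ref{faithful} show that $K/Z$ acts faithfully on $\Sigma_1$ and is almost
simple or $S_4$. In the first case, let $T$ be the socle of $K/Z$ and let $E$
be the derived group of the preimage of $T$ in $K$. Then $E$ is
\emph{quasisimple}: it is perfect, and simple modulo its centre. In the second
case, which we shall rule out, put $T:=K/Z$ and $E:=K$. In both cases
$E\trianglelefteq G$ and $EZ/Z=T$. Finally, let
\[
W:=\{c\in C\mid c\text{ centralizes }K/Z\},\qquad X:=EW .
\]

\begin{lemma}\label{W}
We have $C=YW$ and $Y\cap W=Z$. The group $W$ is central in $X$ and is
$G$-admissible. The group $X$ acts on the $m$ orbits of $W$ with kernel $W$,
and the induced group is permutation isomorphic to $T$ on $\Sigma_1$.
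\end{lemma}

\begin{proof}
An element of $C$ induces an automorphism of $K/Z$ that centralizes $Y/Z$. So
$C=YW$ by Lemma~\ref{prim}(b). The centre of $K/Z$ is trivial, so
$Y\cap W=Z$. For $w\in W$, the map $g\mapsto[g,w]$ is a homomorphism $K\to Z$.
It is trivial on $[K,K]Y$, which contains $E$. Hence $W$ is central in $X$.

Each $W$-orbit meets each $Y$-orbit in exactly one $Z$-orbit, and $E$ fixes
every $Y$-orbit. So $E$ acts on the $W$-orbits as it does on $\Sigma_1$, which
gives the last statement. It also follows that $Zx$ and $Wx$ have the same
stabilizer in $E$, for every point $x$. Different $W$-orbits have different
stabilizers, since $T$ is $2$-transitive and $m>2$. Thus two $Z$-orbits lie in
the same $W$-orbit if and only if they have the same stabilizer in $E$. This
relation is $G$-invariant, so $W$ is $G$-admissible.
\end{proof}

The group $X$ also permutes the $m$ orbits of $W$ on blocks, and we compare
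the two actions.

\begin{lemma}\label{twoactions}
If the actions of $X$ on the $W$-orbits of points and on the $W$-orbits of
blocks are equivalent, then $T=\PSL_2(q)$ and $m=q+1$ for some $q\geq4$.
\end{lemma}

\begin{proof}
Number the $W$-orbits as $\cP_1,\dots,\cP_m$ and $\cB_1,\dots,\cB_m$, so that
$X$ acts on both sets of indices in the same way. Suppose the conclusion
fails. Then $T$ is one of
\[
S_4,\quad A_m\ (m\geq6),\quad M_{11},\quad M_{23},\quad
\PSL_2(11)\ (m=11),\quad \PSL_d(q)\ (d\geq3).
\]
We use two properties of these groups.
\begin{enumerate}
\item[(A)] If $T\neq S_4$, then the stabilizer of an index is generated by
elements that fix at least three indices.
\item[(B)] There is a $T$-orbit $O$ of ordered triples of distinct indices
such that, for each triple $(i,j,l)\notin O$ of distinct indices, some $h$
satisfies $(i,j,h),(j,l,h),(i,l,h)\in O$.
\end{enumerate}
For (A), note that the elements in question generate a non-trivial normal
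subgroup of the stabilizer. For $A_m$, $M_{23}$ and $\PSL_2(11)$ the
stabilizer is simple. For $M_{11}$ it is $M_{10}$, whose only proper
non-trivial normal subgroup $A_6$ does not contain the three-point stabilizer
$Q_8$. The stabilizer of a coordinate point in $\SL_d(q)$ is generated by
transvections and diagonal matrices.

Property (B) is vacuous for $3$-transitive groups. For $\PSL_d(q)$ let $O$
consist of the non-collinear triples. For $\PSL_2(11)$ let $O$ consist of the
triples contained in a block of the invariant $(11,5,2)$ design; the
stabilizer of a block induces $A_5$ on it, so $O$ is an orbit. If
$(i,j,l)\notin O$, then each of the three pairs in it rules out only two of
the eight other indices as a choice for $h$.

The stabilizer $X_i$ of the index $i$ centralizes $W$. So it acts on $\cP_i$
and on $\cB_i$ through homomorphisms $\theta_i,\eta_i:X_i\to W$, both of which
are the identity on $W$.

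\medskip\noindent
{\bf (1)} \emph{If $i\neq j$, then $\theta_i=\eta_j$ on $X_i\cap X_j$.}
Let $g\in X_i\cap X_j$ and $u:=\theta_i(g)\eta_j(g)^{-1}$. The automorphism
$g\eta_j(g)^{-1}$ acts as $(u,1)$ on $\cP_i\times\cB_j$. By $2$-transitivity,
incidence on $\cP_i\times\cB_j$ is invariant under $(u,1)$ for all $i\neq j$.
It is invariant under $(u,u)$, and so also under $(1,u)$. Hence the map that
acts as $u$ on $\cP_1\cup\cB_1$ and as the identity elsewhere lies in $G$. By
Lemma~\ref{half}, $u=1$.

\medskip\noindent
{\bf (2)} \emph{We have $\theta_1\neq\eta_1$.}
Otherwise $\theta_i=\eta_i$ for all $i$. A point of $\cP_1$ and a block of
$\cB_1$ then have the same stabilizer in $X$, so we may identify $\cB$ with
$\cP$ as an $X$-set. Incidence becomes a union of $X$-orbits on
$\cP\times\cP$.

By step (1), $\theta_1=\theta_2$ on $X_1\cap X_2$. So any $W$-equivariant
bijection $\gamma_{12}:\cP_1\to\cP_2$ commutes with $X_1\cap X_2$.
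Transporting it by $X$, we obtain $W$-equivariant bijections
$\gamma_{ij}:\cP_i\to\cP_j$ for $i\neq j$, with
$g\gamma_{ij}g^{-1}=\gamma_{gi,gj}$ for all $g\in X$. For distinct $i,j,l$ we
have $\gamma_{jl}\gamma_{ij}=w_{ijl}\gamma_{il}$ with $w_{ijl}\in W$, and
$w_{ijl}$ has a constant value $w$ on $O$. Replacing every $\gamma_{ij}$ by
$w^{-1}\gamma_{ij}$, we may assume that $w=1$. For $(i,j,l)\notin O$ and $h$
as in (B) we get
\[
\gamma_{lh}\gamma_{jl}\gamma_{ij}=\gamma_{jh}\gamma_{ij}=\gamma_{ih}
=\gamma_{lh}\gamma_{il}.
\]
So $\gamma_{jl}\gamma_{ij}=\gamma_{il}$ for all distinct $i,j,l$. Then
$\gamma_{il}\gamma_{ji}\gamma_{ij}=\gamma_{il}$, and so
$\gamma_{ji}=\gamma_{ij}^{-1}$.

We can therefore identify $\cP$ with $W\times\{1,\dots,m\}$ in such a way that
$W$ acts on the first coordinate and $\gamma_{ij}(a,i)=(a,j)$. Each $g\in X$
acts as $(a,i)\mapsto(w_ga,gi)$ with $w_g\in W$ independent of $i$. Hence two
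pairs $((a,i),(b,j))$ lie in the same $X$-orbit exactly when they agree in
$a^{-1}b$ and in whether $i=j$. Consequently every permutation of the second
coordinate lies in $G$. A transposition fixes $(m-2)v/m\geq v/2$ points,
contrary to Lemma~\ref{half}.

\medskip\noindent
{\bf (3)} \emph{We have $T=S_4$.}
If $g\in X$ fixes three indices $1,j,l$, then step (1) gives
$\theta_1(g)=\eta_j(g)=\theta_l(g)=\eta_1(g)$. For $T\neq S_4$, property (A)
would give $\theta_1=\eta_1$, contrary to step (2).

\medskip\noindent
{\bf (4)} \emph{The case $T=S_4$ is impossible.}
By step (2), $\theta_1\eta_1^{-1}$ is a non-trivial homomorphism from
$X_1/W\cong S_3$ to $W$. So $W$ contains an involution $z$, and some
$g_0\in X_1$ satisfies $\theta_1(g_0)=z$ and $\eta_1(g_0)=1$.

We claim that $4$ does not divide $|W|$. The index $|W:Z|$ is odd, since
$C/Z=Y/Z\times W/Z$ is cyclic. Let $V/Z$ be the normal four-group of $K/Z$,
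and let $Q$ and $U$ be the Sylow $2$-subgroups of the nilpotent group $V$ and
of $Z$. The three subgroups strictly between $Z$ and $V$ are conjugate to
$V\cap Y$, so they are cyclic. Thus $a^2$ generates $U$ for every
$a\in Q\setminus U$. Choose $a,b\in Q$ with $a,b,ab\notin U$. Then
$(ab)^2=a^2b^2[b,a]$, where $[b,a]\in U$ has order at most $2$. If $|U|\geq4$,
the right-hand side is a square in $U$ and cannot generate $U$. This proves
the claim.

So there is a character $\psi:W\to\{\pm1\}$ with $\psi(z)=-1$. Choose
$x\in\cP_1$ and put $f:=\sum_{w\in W}\psi(w)e_{wx}$. Then
$gf=\psi(\theta_1(g))f$ for $g\in X_1$. Taking $g=g_0$, we see that $\iota f$
vanishes on $\cB_1$. The other $3|W|$ blocks form one $X_1$-orbit, so the
entries of $\iota f$ there are $\pm e$ for a single integer $e$. By
(\ref{gram}), $n|W|=3|W|e^2$, that is, $n=3e^2$. But $v$ is even, and the
order of a symmetric design with an even number of points is a square
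\cite[Ch.~II]{BJL}. This is the final contradiction.
\end{proof}

In the next statement we identify the $W$-orbits of points with the elements
of $C/W$.

\begin{theorem}\label{structure}
Let $Z$ be the largest subgroup of $C$ that is normal in $G$. There are
commuting quasisimple normal subgroups $E_1,\dots,E_r$ of $G$, where $r\geq0$,
and $G$-admissible subgroups $W_1,\dots,W_r$ of $C$ with the following
properties.
\begin{enumerate}
\item[(a)] The indices $m_i:=|C:W_i|$ are pairwise coprime, and
$Z=C\cap W_1\cap\dots\cap W_r$.
\item[(b)] The group $E_i$ centralizes $W_i$ and acts trivially on $C/W_j$ for
$j\neq i$. On $C/W_i$ it induces a simple group $T_i$, which is either
$\PSL_d(q)$ acting on the points of $\PG(d-1,q)$ for some $d\geq2$ and $q$, or
$\PSL_2(11)$ acting on the points of the $(11,5,2)$ design.
\item[(c)] There is a hyperplane, respectively a block, $R_i\subseteq C/W_i$
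of this geometry, and there are subsets $\Delta_i,\Delta_i'\subseteq W_i$,
such that $D\cap cW_i$ is a translate of $\Delta_i$ if $cW_i\in R_i$ and a
translate of $\Delta_i'$ otherwise. Moreover
\[
n=n_i\,(|\Delta_i|-|\Delta_i'|)^2,
\]
where $n_i=q^{d-2}$, respectively $n_i=3$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $Y_1,\dots,Y_r$ be all the minimal $G$-admissible subgroups that properly
contain $Z$. Let $E_i$, $T_i$, $W_i$ be the groups $E$, $T$, $W$ attached to
$Y_i$. By Lemma~\ref{W}, $m_i=|Y_i:Z|$. For $i\neq j$ minimality gives
$Y_i\cap Y_j=Z$, so $m_i$ and $m_j$ are coprime. The group
$C\cap W_1\cap\dots\cap W_r$ is admissible, contains $Z$ and contains no
$Y_i$. Hence it equals $Z$, and (a) holds.

Let $i\neq j$. The group $[E_i,E_j]\leq E_i\cap E_j$ centralizes $Z$ and fixes
all orbits of $Y_i\cap Y_j=Z$. So it lies in $Z$ by Proposition~\ref{kernel}.
We show below that $T_i\neq S_4$. Then $E_i$ is perfect, and the three
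subgroups lemma gives $[E_i,E_j]=1$. By coprimality $Y_i\leq W_j$, so $E_i$
fixes every $W_j$-orbit.

Now fix $i$ and drop it from the notation. By Lemma~\ref{orbits}, the actions
of $X$ on the $W$-orbits of points and of blocks have the same character. So
both are $2$-transitive actions of $T$ of degree $m$. If they are equivalent,
then $T=\PSL_2(q)$ and $m=q+1$ by Lemma~\ref{twoactions}. Among the possible
pairs $(T,m)$, a second $2$-transitive action of degree $m$ exists only for
$\PSL_d(q)$ with $d\geq3$, for $\PSL_2(11)$ with $m=11$, and for $A_6$ with
$m=6$, and it is then unique \cite[Sec.~5]{Cameron}. The two actions of $A_6$
have different characters. In the other cases the second action is the one on
hyperplanes, or on the blocks of the $(11,5,2)$ design. This proves (b), and
in particular $T\neq S_4$.

In each case the stabilizer in $X$ of the $W$-orbit of the block $D$ has two
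orbits on $C/W$: a hyperplane or block $R$, and its complement. For $d=2$ a
hyperplane is a single point. This stabilizer is $X_DW$, so $X_D$ has the same
two orbits. An element of $X_D$ commutes with $W$, so its restriction to a
coset of $W$ agrees with a translation. Hence $D$ meets any two cosets in the
same $X_D$-orbit in sets that are translates of each other. This gives
$\Delta$ and $\Delta'$.

The normalizer of $T$ in the symmetric group on $C/W$ is $\PGaL_d(q)$ or
$\PSL_2(11)$. So $C/W$ is a regular automorphism group of the geometry, and
$R$ is a difference set in $C/W$ of order $q^{d-2}$ or $3$. For a non-trivial
character $\chi$ of $C/W$ we have $\chi(D)=(|\Delta|-|\Delta'|)\chi(R)$.
Taking squared absolute values completes the proof of (c).
\end{proof}

\begin{corollary}\label{normal}
We have $G=N_G(C)$ whenever $G$ is solvable. The same holds whenever $D$ has
no decomposition as in Theorem~\ref{structure}(c).
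\end{corollary}

\begin{proof}
In both cases $r=0$, and so $Z=C$.
\end{proof}

\begin{example}
The groups $E_i$ do occur. For the point-hyperplane design of $\PG(d-1,q)$
with $d\geq3$, and for the $(11,5,2)$ design, we have $r=1$ and $W_1=1$. Next
let $q=2^e\geq4$, let $\Delta$ be a $(q-1,q/2,q/4)$ difference set in
$W=\F_q^*$, and consider the GMW difference set
\[
D=\{x\in\F_{q^d}^*\mid \Tr_{\F_{q^d}/\F_q}(x)\in\Delta\}.
\]
Its design admits $\SL_d(q)$; the full group is determined in \cite{Kantor}.
The set $D$ misses the cosets of $W$ in the hyperplane of trace zero, and
meets every other coset in a translate of $\Delta$. We do not know an example
with $r\geq2$.
\end{example}

\section{Non-isomorphism}\label{noniso}

We now use Theorem~\ref{structure} to compare cyclic difference sets with
arbitrary abelian ones. This also completes the description of $G$.

\begin{theorem}\label{abelian}
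Let $E:=E_1\cdots E_r$, with the $E_i$ as in Theorem~\ref{structure}. Every
regular abelian subgroup of $G$ is conjugate to $C$ under $E$. Consequently
$G=E\,N_G(C)$.
\end{theorem}

We prepare the proof with two lemmas.

\begin{lemma}\label{normalize}
Let $T$ be one of the permutation groups in Theorem~\ref{structure}(b). Let
$A$ and $A'$ be regular abelian groups on the same set, both normalizing $T$.
Then some $T$-conjugate of $A$ normalizes $A'$.
\end{lemma}

\begin{proof}
Both groups lie in $\PGaL_d(q)$ or in $\PSL_2(11)$. If $(d,q)=(2,8)$, they
have index $3$ in Sylow $3$-subgroups of $\PGaL_2(8)$, and so are normal in
them. These Sylow subgroups are conjugate under $T$, as $T$ has index $3$. In
all other cases $A$ and $A'$ are conjugate under $T$, by Theorem~\ref{jones}
or by Sylow's theorem.
\end{proof}

\begin{lemma}\label{holomorph}
The only regular abelian subgroup of $N_G(C)$ is $C$.
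\end{lemma}

\begin{proof}
Identify $\cP$ with $\ZZ_v$, and let $A$ be such a subgroup. It consists of
maps $x\mapsto tx+b$. On each primary component of $\ZZ_v$ it induces a
transitive abelian group, which is regular and hence of prime power order. Let
$p^a>1$ be the exact power of a prime $p$ dividing $v$. Then the Sylow
$p$-subgroup $Q$ of $A$ acts trivially on the other primary components. So its
elements have $t\equiv1$ and $b\equiv0\pmod{v/p^a}$. The values of $t$ that
occur in $Q$ form a $p$-group $M$, which embeds in $\ZZ_{p^a}^*$. For $t\in M$
the map $x\mapsto tx$ lies in $G$.

If $a\geq2$, then $1+v/p\notin M$. Indeed, multiplication by $1+v/p$
centralizes the subgroup $P\leq C$ of order $p$ and fixes all its orbits, but
does not lie in $P$. So it is not in $G$, by Proposition~\ref{kernel}. The
structure of $\ZZ_{p^a}^*$ now shows that $M=1$, or else $p=2$, $a\geq3$ and
$M=\{1,t\}$ with $t\equiv-1\pmod{2^{a-1}}$. In the second case $Q$ contains
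the cyclic group of translations of order $2^{a-1}\geq4$ together with an
element inverting it, although $Q$ is abelian. So $M=1$ and $Q\leq C$. As $p$
was arbitrary, $A=C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{abelian}]
Let $A\leq G$ be regular and abelian. On $C/W_i$ both $A$ and $C$ induce
regular abelian groups that normalize $T_i$. We apply Lemma~\ref{normalize}
for each $i$, noting that $E_i$ acts trivially on $C/W_j$ for $j\neq i$. After
conjugating $A$ by an element of $E$, we may thus assume that $A$ normalizes
the group of translations of every $C/W_i$.

Let $a\in A$ and $c\in C$. Then $aca^{-1}$ induces a translation on every
$C/W_i$. As the $m_i$ are pairwise coprime, some $c'\in C$ induces the same
translations. By Theorem~\ref{structure}(a), the element $(c')^{-1}aca^{-1}$
fixes every $Z$-orbit. It centralizes $Z$, because $Z$ is normal in $G$. So it
lies in $Z$ by Proposition~\ref{kernel}. Hence $A$ normalizes $C$, and $A=C$
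by Lemma~\ref{holomorph}.

Finally, for $g\in G$ there is $e\in E$ with $gCg^{-1}=eCe^{-1}$, and so
$g\in E\,N_G(C)$.
\end{proof}

Theorem~\ref{abelian} and Proposition~\ref{babai} give the following stronger
form of Theorem~\ref{main}.

\begin{corollary}\label{abeliancor}
An abelian difference set that is isomorphic to a non-trivial cyclic
difference set is equivalent to it. In particular, no non-trivial symmetric
design arises both from a cyclic group and from a non-cyclic abelian group.
\end{corollary}

We end with Hadamard matrices. A cyclic $(4n-1,2n-1,n-1)$ difference set $D$
gives a Hadamard matrix $M_D$ of order $4n$: take the $\pm1$ incidence matrix
of $\dev D$ and border it with a row and a column of ones. Two Hadamard
matrices are \emph{equivalent} if they differ by permutations and sign changes
of rows and columns. In general, non-isomorphic designs can give equivalent
Hadamard matrices. This does not happen for cyclic designs.

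\begin{corollary}
Let $D$ and $D'$ be cyclic $(4n-1,2n-1,n-1)$ difference sets. Then $M_D$ and
$M_{D'}$ are equivalent if and only if $D$ and $D'$ are equivalent.
\end{corollary}

\begin{proof}
Only the forward implication needs proof. The group $C$ acts on $M_D$, fixing
the border row and the border column and permuting the other rows and the
other columns transitively. An equivalence $\pi$ from $M_{D'}$ to $M_D$
carries the corresponding group of $M_{D'}$ to a group $C'$ of automorphisms
of $M_D$.

If $C$ and $C'$ fix different rows, then $\langle C,C'\rangle$ is transitive
on rows. So, after composing $\pi$ with an automorphism, we may assume that
they fix the same row. If they now fix different columns, then
$\langle C,C'\rangle$ fixes that row and is transitive on columns. So we may
assume that $\pi$ maps the border to the border. All border entries are $1$,
so $\pi$ multiplies all rows and all columns by the same sign, and these signs
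cancel. Thus $\pi$ induces an isomorphism $\dev D'\to\dev D$, and
Theorem~\ref{main} applies.
\end{proof}

\end{document}
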